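\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\title[Random walks in non-uniformly mixing environments]{Limit theorems for random walks in non-uniformly mixing dynamic environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a law of large numbers and an annealed invariance principle, in every dimension, for random walks in a class of dynamic random environments that mix in time at a polynomial rate, on average but not uniformly. No smallness or monotonicity is required of the walk. The class contains every Markovian environment with a spectral gap, such as the FA1f and East models at any density, and the contact process in its whole supercritical phase. A union bound in the proof resembles the counting of backward paths used by Mountford and Valle for the FA1f model.
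\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\xi=(\xi_n)_{n\in\IZ}$ be a stationary Markov chain on a standard Borel space, on which $\IZ^d$, $d\ge1$, acts by measurable maps $\tau_x$. One may think of $\xi_n$ as the history of an infinite particle system during $[n,n+1]$, or as the marks of its Harris construction in that interval. Put $\theta_{x,n}\xi=(\tau_x\xi_{n+k})_{k\in\IZ}$, and suppose that the law $\IP$ of $\xi$ is invariant under all these shifts. We write $\cF_I=\sigma(\xi_k:k\in I)$, with the abbreviations $\cF_{\le n}$ and $\cF_{\ge n}$.

Let $\omega=\omega(\xi)$ be a random probability vector on $\IZ^d$. Given $\xi$, the random walk in this dynamic environment is the Markov chain with $X_0=0$ and
$$
P_\xi\big(X_{n+1}=x+z \,\big|\, X_n=x\big)=\omega(\theta_{x,n}\xi)(z).
$$
Its annealed law is $\rP=\IE P_\xi$. We denote the increments by $Z_n=X_{n+1}-X_n$, and the environment seen from the walk by $\Theta_n=\theta_{X_n,n}\xi$.

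Two coefficients measure the memory of the environment. The first is the strong mixing coefficient of the chain,
$$
\alpha(n)=\sup\big\{|\Cov(f,g)| : 0\le f,g\le1,\ f\in\cF_{\le0},\ g\in\cF_{\ge n}\big\},
$$
where $f\in\cF$ means that $f$ is $\cF$-measurable. The second is
$$
\delta(n)=\IE\,\|\omega-\omega^{(n)}\|,\qquad \omega^{(n)}=\IE\big[\omega\,\big|\,\cF_{[-n,n]}\big],
$$
where $\|\cdot\|$ is the total variation distance. Our assumptions are the following.
\begin{itemize}
\item[(A1)] For some $a>0$ and $M<\infty$, almost surely $\sum_z e^{a|z|}\omega(z)\le M$.
\item[(A2)] For some $\varepsilon\in(0,1)$, the set $\cZ=\{z:\omega(z)\ge\varepsilon \text{ a.s.}\}$ is not empty.
\item[(A3)] $\alpha(n)+\delta(n)\le C_0\,n^{-K}$ for all $n\ge1$, where $K=6d+8$.
\end{itemize}

When the environment forgets its past uniformly over initial configurations, the walk is well understood. The law of large numbers was proved in \cite{AHR}, following \cite{CZ}, and a central limit theorem in \cite{RV}. Uniformity fails for the Fredrickson-Andersen one spin facilitated model (FA1f), the East model and the supercritical contact process, since each of them has an absorbing configuration besides its equilibrium.

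Much less is known without uniformity. For environments with a spectral gap, Avena, Blondel and Faggionato \cite{ABF} proved both limit theorems for walks that are small perturbations, compared with the gap, of a walk preserving the equilibrium measure. Blondel, Hil\'ario and Teixeira \cite{BHT} obtained a non-perturbative law of large numbers under polynomial decay of covariances. Their argument is one-dimensional, as is its extension in \cite{All}. On the contact process, a central limit theorem is known for $d=1$ \cite{MVa}, and laws of large numbers in higher dimensions for special walks or parameters \cite{BH,Bet}. There are also general criteria valid in any dimension. Those of \cite{BV} require mixing conditionally on what the walk has observed, and that of \cite{ABBT} requires an exact renewal structure in the environment.

To our knowledge it has remained open whether a spectral gap alone implies the law of large numbers when $d\ge2$, or the central limit theorem in any dimension. Both follow from our main result.

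\medskip

\begin{theorem}\label{thm:main}
Assume (A1)--(A3). There exist $v\in\mathbb R^d$ and a nonnegative definite matrix $\Sigma$ such that $X_n/n\to v$ almost surely and, under $\rP$,
$$
\Big(\frac{X_{\lfloor nt\rfloor}-ntv}{\sqrt n}\Big)_{t\ge0}
$$
converges in law, in the Skorokhod space, to a centred Brownian motion with covariance $\Sigma$. If $\cZ$ is not contained in an affine hyperplane, then $\Sigma$ is positive definite.
\end{theorem}

\medskip

\begin{corollary}\label{cor}
Let $(\eta_t)$ be a stationary, translation invariant, c\`adl\`ag Markov process on $\{0,1\}^{\IZ^d}$. Consider the continuous time walk that jumps from $x$ to $x+z$ at rate $r_z(\tau_x\eta_t)$, where the $r_z$ are local functions and all but finitely many of them vanish. Suppose that one of the following holds.
\begin{itemize}
\item[(i)] The semigroup of $\eta$ satisfies $\Var(P_tf)\le e^{-2\gamma t}\Var(f)$ for some $\gamma>0$ and all square integrable $f$.
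\item[(ii)] $\eta$ is an attractive finite range spin system in its upper invariant measure, and the density at time $t$ of the system started from all ones exceeds the stationary density by at most $Ct^{-K}$.
\end{itemize}
Then the walk satisfies the law of large numbers and the annealed invariance principle. The covariance is positive definite if $r_{e_1},\dots,r_{e_d}$ are strictly positive.
\end{corollary}

Case (i) contains the East model and the FA$j$f models, $1\le j\le d$, at every density \cite{CMRT}. Case (ii) contains the contact process at every supercritical infection rate, by duality and \cite[Theorem I.2.30]{Lig}.

Under a spectral gap we also obtain exponential convergence of the environment seen from the walk, without the smallness condition of \cite{ABF}.

\medskip

\begin{theorem}\label{thm:exp}
Assume (A1) and (A2), and that $\omega\in\cF_{[-\ell,\ell]}$ for some $\ell$, which we may take to be a power of two. Suppose that $|\Cov(f,g)|\le C_0e^{-\gamma n}\|f\|_2\|g\|_2$ for all $f\in L^2(\cF_{\le0})$ and $g\in L^2(\cF_{\ge n})$, with $\gamma>0$. Then there are a probability density $f_*\in L^2(\cF_{[-\ell,\ell]})$ and $c,C>0$ such that
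$$
\big|\rE\, g(\Theta_n)-\IE[f_*g]\big|\le Ce^{-cn}\|g\|_2
$$
for all $n\ge0$ and $g\in L^2(\cF_{\ge-\ell})$. If $\omega_0$ and $\omega_1$ both satisfy these hypotheses, with a common point in their sets $\cZ$, then the speed for $(1-t)\omega_0+t\omega_1$ is real analytic in $t\in[0,1]$.
\end{theorem}

\medskip

\begin{remark}
In Theorem \ref{thm:main} the environment $\omega$ need not be Markovian, and it may depend on the future of $\xi$. For instance, let $\omega$ satisfy (A1) and (A2) and be a Lipschitz function of $\sum_{y,k}b(y,k)W_{y,k}$, where the $W_{y,k}$ are independent standard Gaussian variables. Then (A3) holds as soon as $\sum_{|k|>n}\sum_yb(y,k)^2\le Cn^{-2K}$.
\end{remark}

\begin{remark}
We have not optimized $K$. We assume no mixing in space, so a quenched invariance principle cannot hold in this generality. The theorem does not cover conservative environments such as the exclusion process. It also needs an underlying Markov chain, which \cite{BHT} does not.
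\end{remark}

\medskip

The proof has a parallel in the work of Mountford and Valle \cite{MV} on the convergence of the FA1f model (see \cite{HT} for later developments). There, the memory of the initial configuration travels along a path that depends on the process in an uncontrolled way. They do not try to locate this path. After a warming up stage, they bound all coarse-grained backward paths at once, and show that each of them meets a block in which the memory is erased.

We likewise avoid locating the trajectory of the walk. Followed backward for a time $s$, it can only have come from about $s^d$ sites, and the mixing of the environment beats this number. If the walk sees a rare event now, then it probably saw a much rarer one a long time ago, and an induction shows that this is unlikely. The erasing blocks are runs of steps that ignore the environment, a device due to Comets and Zeitouni \cite{CZ}. The point is that their length can be kept fixed, although the environment does not mix uniformly.

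We need a slightly larger family of walks. Let $\ID=\{1,2,4,\dots\}$ and $\omega^{(\infty)}=\omega$. A \emph{schedule} assigns to each time $k\ge0$ either a \emph{radius} $\rho_k\in\ID\cup\{\infty\}$ or a \emph{forced step} $z\in\cZ$. At time $k$, a \emph{scheduled walk} located at $x$ takes a step with law $\omega^{(\rho_k)}(\theta_{x,k}\xi)$ in the first case, and takes the step $z$ in the second. The original walk has radius $\infty$ at all times. We use the notation $X,Z,\Theta,P_\xi,\rP$ for scheduled walks as well. All their step distributions satisfy (A1) with $M/\varepsilon$ in place of $M$.

Constants $c,C,C_i$ depend only on $d$ and on the constants in the assumptions. Theorem \ref{thm:main} is a consequence of the following loss of memory.

\medskip

\begin{proposition}\label{prop:main}
Assume (A1)--(A3). There are probability measures $\pi_N$, $N\ge1$, on $(\IZ^d)^{\IZ_+}$ with the following property. Let $m\ge0$ and let $X$ be a scheduled walk with radius $\infty$ at all times $k\ge m$. Then, for all $A\in\sigma(X_0,\dots,X_m)$ and all measurable $B$,
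$$
\Big|\rP\big(A\cap\{(Z_{m+N+k})_{k\ge0}\in B\}\big)-\rP(A)\,\pi_N(B)\Big|\le CN^{-3/2}.
$$
\end{proposition}

\medskip

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: a stationary limit.} Let $\lambda_n$ be the law of $(Z_{n+k})_{k\ge0}$ for the original walk. By the proposition, $\|\lambda_{m+N}-\pi_N\|\le CN^{-3/2}$ for every $m$. So $\lambda_n$ converges in total variation to a shift invariant law $\pi$, and the proposition remains true with $\pi$ in place of $\pi_N$.

It follows that $(Z_k)$ is strongly mixing under $\rP$, with coefficients $O(N^{-3/2})$. The same bound holds under each $\lambda_n$, hence under $\pi$. By Fatou's lemma, $Z_0$ has an exponential moment under $\pi$. Let $v$ be its mean.

\smallskip

\emph{Step 2: the limit theorems.} The event that the averages of the increments converge to $v$ is shift invariant. It has $\pi$-probability one by the ergodic theorem. Its $\lambda_n$-probability does not depend on $n$, so it is also one.

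We use the invariance principle of \cite{DMR} in the following form. If $(U_k)$ is a centred stationary real sequence with a finite eighth moment and strong mixing coefficients $O(N^{-3/2})$, then $\sigma^2=\sum_{k\in\IZ}\Cov(U_0,U_{|k|})$ converges absolutely, and $n^{-1/2}\sum_{k<nt}U_k$ converges in law to $\sigma$ times a standard Brownian motion.

Apply this under $\pi$ to $u\cdot(Z_k-v)$, $u\in\mathbb R^d$, and define $\Sigma$ by $u\cdot\Sigma u=\sigma^2$. This gives tightness of the vector valued process and the Gaussian limit of each of its increments. Increments over disjoint intervals are asymptotically independent, by mixing. So the invariance principle holds under $\pi$. Deleting a fixed number $m$ of steps does not affect the scaling limit, and $\|\lambda_m-\pi\|\to0$. Hence it holds under $\rP$.

\smallskip

\emph{Step 3: non-degeneracy.} Fix a unit vector $u$. Davydov's covariance inequality gives $|\Cov_\rP(u\cdot Z_i,u\cdot Z_{i+N})|\le CN^{-9/8}$. As $i\to\infty$ these covariances converge to those under $\pi$. Therefore $\Var_\rP(u\cdot X_n)/n\to u\cdot\Sigma u$.

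For any walk as in Proposition \ref{prop:main}, H\"older's inequality gives $|\rE Z_{m+N}-v|\le CN^{-9/8}$. Summing over $N$,
\begin{equation}\label{eq:mean}
\big|\rE[X_n-X_m]-(n-m)v\big|\le C_*\qquad(n\ge m).
\end{equation}

Since $\cZ$ is not in a hyperplane, some $z\in\cZ$ has $u\cdot(z-v)\ne0$. Fix $k$ with $k|u\cdot(z-v)|\ge3C_*+1$. By (A2), we can construct the walk from independent coins, independent of $\xi$, each of which imposes the step $z$ with probability $\varepsilon$. Let $I_j$ be the indicator that all the coins at times $jk,\dots,(j+1)k-1$ do so. Given $I_j=1$, the walk is a scheduled walk with $k$ forced steps. Three applications of \eqref{eq:mean} show that, for $(j+1)k\le n$,
$$
\big|\rE[u\cdot X_n\mid I_j=1]-\rE[u\cdot X_n]\big|\ge1 .
$$
Thus $|\Cov(u\cdot X_n,I_j)|\ge\varepsilon^k$. The $I_j$ are independent and have variance at most $\varepsilon^k$, so Bessel's inequality gives $\Var_\rP(u\cdot X_n)\ge\lfloor n/k\rfloor\varepsilon^k$. Hence $u\cdot\Sigma u>0$.
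\end{proof}

\medskip

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\omega$ be the law of the position at time one, given the environment. The total jump rate is bounded by some $\Lambda$, so (A1) holds and $\omega(0)\ge e^{-\Lambda}$. Also $\omega(e_i)\ge e^{-\Lambda}\min r_{e_i}$. The displacements between integer times are dominated by a multiple of independent Poisson variables, and are negligible. It remains to check (A3).

In case (i) take $\xi_n=(\eta_{n+t})_{0\le t\le1}$. Then $\delta(n)=0$ and $\alpha(n)\le e^{-\gamma(n-1)}$.

In case (ii) let $\xi_n$ be the marks in $[n,n+1)$ of a monotone Harris construction. They are independent, so $\alpha(n)=0$. The system $\eta^n$ started from all ones at time $-n$ decreases to a version of $\eta$ as $n\to\infty$. By hypothesis, $\IP(\eta^n_t(x)\ne\eta_t(x))\le Cn^{-K}$ for $t\in[0,1]$.

Let $\tilde\omega\in\cF_{[-n,n]}$ be defined as $\omega$ is, with $\eta^n$ in place of $\eta$. Couple the two walks so that they can separate only where their rates differ. The probability of visiting $x$ before time one has a deterministic bound that is summable in $x$, so $\IE\|\omega-\tilde\omega\|\le Cn^{-K}$. Finally, $\delta(n)\le2\IE\|\omega-\tilde\omega\|$.
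\end{proof}

\medskip

\section{Proof of Proposition \ref{prop:main}}

There are three stages. In the first we show that, after warming up, the walk is unlikely to see a rare event, however long it has been running. In the second we show that a block of forced steps of fixed length erases a fixed fraction of the memory. In the third we iterate this estimate. We then prove the proposition, and end with Theorem \ref{thm:exp}.

\medskip

\subsection{First Stage.}\label{first}

We begin by counting paths. By (A1) and Chebyshev's inequality, given $\xi$ and the past, a scheduled walk makes the displacement $z$ in $k$ steps with probability at most $c_k(z)=1\wedge\big((M/\varepsilon)^ke^{-a|z|}\big)$. Moreover $\sum_zc_k(z)\le C(k+1)^d$. For $h\ge0$ put $U_kh=\sum_zc_k(z)\,h\circ\theta_{z,k}$. Then
\begin{equation}\label{eq:count}
E_\xi\big[h(\Theta_{m+k})\,\big|\,X_0,\dots,X_m\big]\le U_kh(\Theta_m),
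\qquad \IE\, U_kh\le C(k+1)^d\,\IE h .
\end{equation}

Put $C_1=2^{K+1}C_0$. For an integer $r\ge1$, call a function $h$ of $\xi$ \emph{$r$-small} if
$$
0\le h\le1,\qquad h\in\cF_{\ge-r},\qquad \IE h\le C_1r^{-K}.
$$
By (A3), $D_r=\|\omega^{(r)}-\omega^{(r/2)}\|$ is $r$-small for every $r\in\ID$, $r\ge2$.

Next we describe how to reduce the dependence of a walk on the environment. Let $\langle i\rangle$ be the largest power of two not exceeding $i$, with $\langle\infty\rangle=\infty$. Given a scheduled walk $X$ and $i_k\in\{1,2,\dots,\infty\}$, its \emph{shortening} $X'$ has radii $\rho_k\wedge\langle i_k\rangle$ and the same forced steps. Step $k$ of $X'$ then uses only the $\xi_j$ with $|j-k|\le i_k$.

Since $\omega^{(r)}\to\omega$ almost surely along $\ID$, the step distributions of $X$ and $X'$ at $(x,k)$ differ by at most $\sum_{r\in\ID,\,r>i_k}D_r(\theta_{x,k}\xi)$. Couple their steps optimally for as long as they agree. Then
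\begin{equation}\label{eq:short}
P_\xi(X\ne X')\le\sum_{k\ge0}\ \sum_{r\in\ID,\ r>i_k}E_\xi\, D_r(\Theta_k).
\end{equation}
We will use the elementary bounds
\begin{equation}\label{eq:sums}
\sum_{r\in\ID,\ r>i}r^{-3}\le2i^{-3},\qquad\sum_{i>s}2i^{-3}\le s^{-2}.
\end{equation}

Finally we allow the environment to start out of equilibrium. For an integer $T\ge0$, a probability density $F$ with respect to $\IP$ is \emph{$T$-admissible} if $F\in\cF_{\le T/2}$ and $F\le1+T^{2d+2}$. We write $\rP^F=\IE[FP_\xi]$. The density $F=1$ is $0$-admissible.

\medskip

\begin{lemma}\label{lem:warm}
There exists $r_0\ge4$ such that the following hold for every scheduled walk, every $T$ and every $T$-admissible $F$.
\begin{itemize}
\item[(a)] If $n\ge0$, $r\ge r_0$, $n+4r\ge T$ and $h$ is $r$-small, then
$$\rE^Fh(\Theta_n)\le r^{-3}.$$
\item[(b)] If $m\ge T/2$, $s\ge r_0$, $m+4s\ge T$, and $H\in\cF_{\ge2s}$ takes values in $[0,1]$, then
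$$\big|\rE^FH(\Theta_m)-\IE H\big|\le3s^{-2}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Fix the walk, $T$ and $F$. We prove two implications, which together give the lemma by induction on time.

\smallskip

\noindent\emph{Step 1: (a) at all times up to $m$ implies (b) at time $m$.}

Shorten the walk with $i_k=s+m-k$ for $k<m$, and $i_k=\infty$ for $k\ge m$. If $k<m$ and $r>i_k$, then $r\ge r_0$ and $k+4r\ge m+4s\ge T$. So (a) applies to every term of \eqref{eq:short}, and \eqref{eq:sums} gives
\begin{equation}\label{eq:close}
\rP^F(X_m\ne X'_m)\le s^{-2}.
\end{equation}

Put $\bar H=\IE[H\mid\cF_{\le s}]$. For each $x$, the weight $F\,P_\xi(X'_m=x)$ is $\cF_{\le m+s}$-measurable. By shift invariance, $\bar H\circ\theta_{x,m}$ is the conditional expectation of $H\circ\theta_{x,m}$ given $\cF_{\le m+s}$. Summing over $x$,
$$
\rE^FH(\theta_{X'_m,m}\xi)=\rE^F\bar H(\theta_{X'_m,m}\xi).
$$

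By the Markov property, $\bar H$ is a function of $\xi_s$ alone. Also
$$
\IE|\bar H-\IE H|=2\Cov\big(\mathbf 1_{\{\bar H>\IE H\}},H\big)\le2\alpha(s).
$$
Hence $|\bar H-\IE H|$ is $s$-small, and (a) at time $m$ gives $|\rE^F\bar H(\Theta_m)-\IE H|\le s^{-3}$. Using \eqref{eq:close} twice, we obtain (b), with the bound $2s^{-2}+s^{-3}\le 3s^{-2}$.

\smallskip

\noindent\emph{Step 2: (b) at all times before $n$ implies (a) at time $n$.}

Put $s=r^2\ge4r$ and $m=n-3s$. There are two cases.

Suppose first that $m<T/2$; this includes the case $n=0$. Then $T\le n+4r<T/2+4s$, so $T<8s$ and $n<7s$. By \eqref{eq:count}, applied from time zero,
$$
\rE^Fh(\Theta_n)\le(1+T^{2d+2})\,C(n+1)^d\,C_1r^{-K}\le Cr^{6d+4-K}=Cr^{-4}.
$$

Suppose now that $m\ge T/2$. Then $m+4s=n+s\ge T$. The function $H=1\wedge U_{3s}h$ is measurable with respect to $\cF_{\ge3s-r}\subset\cF_{\ge2s}$. By \eqref{eq:count} and (b) at time $m$,
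$$
\rE^Fh(\Theta_n)\le\rE^FH(\Theta_m)\le\IE H+3s^{-2}\le Cr^{2d-K}+3r^{-4}.
$$

The constants in the last two displays do not depend on $r_0$. So both bounds are at most $r^{-3}$ once $r_0$ is large.
\end{proof}

\medskip

\subsection{Second Stage.}\label{second}

Fix $\ell\in\ID$ and consider the walk with radius $\ell$ at all times. The environment seen from it has transition operator
$$
Qg=\sum_z\omega^{(\ell)}(z)\,g\circ\theta_{z,1}.
$$
This operator maps bounded $\cF_{\ge-\ell}$-measurable functions to functions of the same kind. In the next lemma it is essential that $L$ and $p$ do not depend on $\ell$.

\medskip

\begin{lemma}\label{lem:block}
There are $L\ge1$ and $p>0$ with the following property. Let $\ell\in\ID$, let $F$ and $F'$ be $2\ell$-admissible, and let $g\in\cF_{\ge-\ell}$ take values in $[0,1]$. Then, for $n=3\ell+3L$,
$$
\big|\IE[(F-F')\,Q^ng]\big|\le1-p .
$$
\end{lemma}

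\begin{proof}
Take $L=\max(r_0,5)$, $T=2\ell$ and $z_0\in\cZ$. Let $Y$ be the walk with forced step $z_0$ at the times $T\le k<T+3L$, and with radius $\ell$ at all other times. Since $\omega^{(\ell)}(z_0)\ge\varepsilon$, the quenched law of the walk with constant radius $\ell$ dominates $\varepsilon^{3L}$ times that of $Y$. So
\begin{equation}\label{eq:split}
Q^ng(\xi)=\varepsilon^{3L}E_\xi\, g(\theta_{Y_n,n}\xi)+(1-\varepsilon^{3L})R(\xi),\qquad0\le R\le1 .
\end{equation}

Let $Y'$ be the shortening of $Y$ with $i_k=\infty$ for $k<T+3L$, and $i_k=k-T-2L$ afterwards. By \eqref{eq:short}, Lemma \ref{lem:warm}(a) and \eqref{eq:sums},
$$
\rP^F(Y\ne Y')\le\sum_{i\ge L}2i^{-3}\le2L^{-2}.
$$

From time $T$ on, $Y'$ uses only the $\xi_j$ with $j\ge T+2L$. The value $g(\theta_{x,n}\xi)$ uses only those with $j\ge n-\ell=T+3L$. Consequently
$$
E_\xi\big[g(\theta_{Y'_n,n}\xi)\,\big|\,Y_T\big]=H(\theta_{Y_T,T}\xi)
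$$
for a function $H\in\cF_{\ge2L}$ with values in $[0,1]$, which does not depend on $F$. Lemma \ref{lem:warm}(b), with $m=T$ and $s=L$, now gives
$$
\big|\rE^Fg(\theta_{Y_n,n}\xi)-\IE H\big|\le5L^{-2}.
$$
The same holds for $F'$, so the two expectations differ by at most $10L^{-2}\le1/2$. By \eqref{eq:split} we may take $p=\varepsilon^{3L}/2$.
\end{proof}

\medskip

\subsection{Third Stage.}\label{third}

To iterate Lemma \ref{lem:block} we pass to densities. By the Markov property,
\begin{equation}\label{eq:markov}
W\in L^1(\cF_{\le\ell})\quad\Longrightarrow\quad\IE[W\mid\cF_{\ge-\ell}]\in\cF_{[-\ell,\ell]} .
\end{equation}
Hence the formula
$$
\cS f=\IE\Big[\sum_z\big(f\,\omega^{(\ell)}(z)\big)\circ\theta_{z,1}^{-1}\,\Big|\,\cF_{\ge-\ell}\Big]
$$
defines an operator on $L^1(\cF_{[-\ell,\ell]})$. It is positive and preserves integrals, so it does not increase the $L^1$ norm. For bounded $g\in\cF_{\ge-\ell}$ we have
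\begin{equation}\label{eq:dual}
\IE[g\,\cS^kf]=\IE[f\,Q^kg].
\end{equation}
Since $Q^kg\le U_kg$ for $g\ge0$, \eqref{eq:count} and \eqref{eq:dual} give
\begin{equation}\label{eq:sup}
\|\cS^kf\|_\infty\le C(k+1)^d\,\|f\|_\infty .
\end{equation}

For large $N$, let $\ell=\ell(N)$ be the largest power of two not exceeding $N/(\log N)^2$.

\medskip

\begin{lemma}\label{lem:iterate}
Fix $C_2>0$. For all large $N$, every $f\in\cF_{[-\ell,\ell]}$ with $\IE f=0$, $\|f\|_1\le2$ and $\|f\|_\infty\le C_2\ell^d$ satisfies $\|\cS^Nf\|_1\le N^{-3/2}$.
\end{lemma}

\begin{proof}
The sequence $u_k=\|\cS^kf\|_1$ is nonincreasing. Suppose that $u_N>N^{-3/2}$. For $k\le N$, normalize the positive and negative parts of $\cS^kf$ to write
$$
\cS^kf=\tfrac12u_k\,(F-F'),
$$
where $F,F'\in\cF_{[-\ell,\ell]}$ are probability densities. By \eqref{eq:sup}, they are bounded by $CN^{2d+3/2}$. For large $N$ this is less than $(2\ell)^{2d+2}$, so $F$ and $F'$ are $2\ell$-admissible.

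Let $n=3\ell+3L$. Lemma \ref{lem:block} and \eqref{eq:dual} give $\|\cS^n(F-F')\|_1\le2(1-p)$, that is, $u_{k+n}\le(1-p)u_k$. Therefore
$$
u_N\le2(1-p)^{\lfloor N/n\rfloor}\le Ce^{-c(\log N)^2},
$$
which is a contradiction for large $N$.
\end{proof}

\medskip

\subsection{Proof of Proposition \ref{prop:main}.}

By enlarging $C$ we may assume that $N$ is large. Let $\ell=\ell(N)$, and let $X'$ be the shortening of $X$ with
$$
i_k=\ell+\operatorname{dist}\big(k,[m,m+N]\big).
$$
Use \eqref{eq:short}, Lemma \ref{lem:warm}(a) with $F=1$ and $T=0$, and \eqref{eq:sums}. This gives
$$
\rP(X\ne X')\le2(N+1)\ell^{-3}+2\ell^{-2}\le CN^{-3/2}.
$$
So it is enough to prove the estimate for $X'$. From now on $A$, $Z$ and $\Theta$ refer to this walk.

Before time $m$, the walk $X'$ uses only the $\xi_j$ with $j\le m+\ell$. By \eqref{eq:markov}, the function
$$
f=\IE\Big[\sum_xP_\xi(A,\ X'_m=x)\circ\theta_{x,m}^{-1}\,\Big|\,\cF_{\ge-\ell}\Big]
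$$
is $\cF_{[-\ell,\ell]}$-measurable. For bounded $g\in\cF_{\ge-\ell}$ it satisfies $\rE[\mathbf 1_A\,g(\Theta_m)]=\IE[fg]$. In particular $\IE f=\rP(A)$.

Let $G_B(\xi)$ be the quenched probability that the increments of the walk with radii $\rho_k=\langle\ell+k\rangle$, $k\ge0$, belong to $B$. Then $G_B\in\cF_{\ge-\ell}$. The walk $X'$ has radius $\ell$ during $[m,m+N]$, and radius $\langle\ell+k\rangle$ at time $m+N+k$. Therefore
\begin{equation}\label{eq:repr}
\rP\big(A\cap\{(Z_{m+N+k})_{k\ge0}\in B\}\big)=\IE[f\,Q^NG_B]=\IE[G_B\,\cS^Nf].
\end{equation}
Define $\pi_N(B)=\IE[Q^NG_B]=\IE[G_B\,\cS^N1]$. This is a probability measure, and it depends neither on $m$, nor on $A$, nor on the schedule.

It remains to truncate $f$. We claim that there is $C_2\ge1$ such that, for every $h\in\cF_{\ge-\ell}$ with values in $[0,1]$,
\begin{equation}\label{eq:ui}
\IE[fh]\le\rE\, h(\Theta_m)\le C_2\ell^d\,\IE h+3\ell^{-2}.
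\end{equation}
For $m<3\ell$ this follows from \eqref{eq:count}. For $m\ge3\ell$, \eqref{eq:count} gives $\rE\, h(\Theta_m)\le\rE H(\Theta_{m-3\ell})$, where $H=1\wedge U_{3\ell}h\in\cF_{\ge2\ell}$. The claim then follows from Lemma \ref{lem:warm}(b) with $s=\ell$.

Put $f_1=f\wedge C_2\ell^d$. Taking $h=\mathbf 1_{\{f>C_2\ell^d\}}$ in \eqref{eq:ui} gives $\|f-f_1\|_1\le3\ell^{-2}$. Lemma \ref{lem:iterate} applies to $f_1-\IE f_1$. Hence
$$
\big\|\cS^Nf-\rP(A)\,\cS^N1\big\|_1\le N^{-3/2}+6\ell^{-2}\le CN^{-3/2}.
$$
Together with \eqref{eq:repr}, this proves the proposition. \qed

\medskip

\subsection{Proof of Theorem \ref{thm:exp}.}

Here $\omega=\omega^{(\ell)}$, and the three stages reduce to two inequalities between norms. We combine them as in the proof of Harris' theorem in \cite{HM}. A related abstract criterion for positive semigroups is given in \cite{Hino}.

For $f\in L^2(\cF_{[-\ell,\ell]})$ put $\Pi_{z,n}f=\IE[f\circ\theta_{z,n}^{-1}\mid\cF_{\ge-\ell}]$. By hypothesis, for $n>2\ell$,
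$$
\|\Pi_{z,n}f-\IE f\|_2\le\beta_n\|f\|_2,\qquad\beta_n=C_0e^{-\gamma(n-2\ell)} .
$$
From $Q^ng\le U_ng$ for $g\ge0$ and \eqref{eq:dual}, we get $|\cS^nf|\le\sum_zc_n(z)\,\Pi_{z,n}|f|$. So $\cS$ is bounded on $L^2$, and for $n>2\ell$,
$$
\|\cS^nf\|_2\le Cn^d\big(\|f\|_1+\beta_n\|f\|_2\big).
$$
Choose $n_0>2\ell$ and $b\ge1$ such that $\|\cS^{n_0}f\|_2\le b\|f\|_1+\frac12\|f\|_2$. Iterating, for $n=kn_0$,
\begin{equation}\label{eq:ly}
\|\cS^nf\|_2\le2b\|f\|_1+2^{-k}\|f\|_2 .
\end{equation}

For $z_0\in\cZ$, the operator $\cS^n-\varepsilon^n\Pi_{nz_0,n}$ is positive and multiplies integrals by $1-\varepsilon^n$. So, if $\IE f=0$,
\begin{equation}\label{eq:doeblin}
\|\cS^nf\|_1\le(1-\varepsilon^n)\|f\|_1+\varepsilon^n\beta_n\|f\|_2 .
\end{equation}

Fix $k$ so large that $4b\beta_n+2^{-k}\le1/2$. Consider the norm
$$
\|f\|_*=\|f\|_1+\frac{\varepsilon^n}{4b}\|f\|_2,
$$
which is equivalent to the $L^2$ norm. By \eqref{eq:ly} and \eqref{eq:doeblin}, $\|\cS^nf\|_*\le(1-\varepsilon^n/2)\|f\|_*$ whenever $\IE f=0$. Applying this to $\cS1-1$ shows that $\cS^j1$ converges exponentially fast in $L^2$ to a probability density $f_*$. Since $\rE\, g(\Theta_j)=\IE[g\,\cS^j1]$, the first assertion follows.

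We have also shown that $1$ is a simple isolated eigenvalue of $\cS$ on $L^2$. Along $(1-t)\omega_0+t\omega_1$ the operator $\cS$ is affine in $t$. So $f_*$ is analytic in $t$, by the perturbation theory of simple isolated eigenvalues \cite[Chapter VII]{Kato}. The same is then true of $v=\IE\big[f_*\sum_zz\,\omega(z)\big]$. \qed

\end{document}
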